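\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\def\rmlabel{\upshape({\itshape\roman*\,})}

\begin{document}

\title[Squares of tight Hamiltonian cycles in large uniformity]{Minimum degree condition for squares of tight Hamiltonian cycles in hypergraphs of large uniformity}
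\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 05C65. Secondary: 05C45}
\keywords{Powers of Hamiltonian cycles, P\'osa's conjecture, hypergraphs}

\begin{abstract}
We show that the minimum $d$-degree threshold for the square of a tight Hamiltonian cycle in $k$-uniform hypergraphs is
\[
1-\Big(\sqrt{\tfrac{128}{27\pi}}+o(1)\Big)\frac{1}{k\sqrt{k-d}}\,,
\]
where $k\to\infty$ and $1\le d\le k-\log^3k$. For every higher power we determine, in the same range, the distance of the threshold from~$1$ up to a constant factor.
\end{abstract}

\maketitle

\section{Introduction}

Dirac's theorem has been extended from graphs to hypergraphs, and from cycles to powers of cycles. Much less is known when the two extensions are combined. We study the combined problem in hypergraphs of large uniformity.

\subsection{Background and main result}
By a theorem of Dirac~\cite{Dirac}, minimum degree $n/2$ forces a Hamiltonian cycle in a graph on $n\ge3$ vertices. P\'osa conjectured that $2n/3$ forces the square of such a cycle, and Seymour conjectured that $sn/(s+1)$ forces its $s$-th power. Koml\'os, S\'ark\"ozy, and Szemer\'edi~\cite{KSS} proved this for large~$n$.

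Let $H=(V,E)$ be a $k$-uniform hypergraph on $n$ vertices. Its \emph{minimum $d$-degree} $\delta_d(H)$ is the least number of edges containing a $d$-element set. The \emph{$s$-th power of a tight Hamiltonian cycle} is a cyclic ordering of~$V$ in which any $k+s-1$ consecutive vertices span a clique. For $s=2$ we speak of the \emph{square}. We write $\alpha^{(k)}_d(s)$ for the infimum of all~$\alpha$ such that $\delta_d(H)\ge\alpha\binom{n-d}{k-d}$ forces this structure for all sufficiently large~$n$.

Most of the work so far concerns $s=1$. R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS} proved $\alpha^{(k)}_{k-1}(1)=1/2$. The value $\alpha^{(k)}_{k-2}(1)=5/9$ was found for $k=3$ in~\cite{RRRSS}, for $k=4$ by Polcyn, Reiher, R\"odl, Ruci\'nski, Schacht, and Sch\"ulke~\cite{PRRRSS}, and in general in~\cite{LS22,PRRS}. Lang, Schacht, and Volec~\cite{LSV} obtained $\alpha^{(k)}_{k-3}(1)=5/8$. In~\cite{PRRRSS} it was asked whether the threshold always depends on $k-d$ alone. Constructions of Han and Zhao~\cite{HZ} suggest that it does, with a value close to $1-\sqrt{2/(\pi(k-d))}$ for large $k-d$. Lin, Wang, Zhang, and Zhou~\cite{LWZZ} recently showed that these constructions are optimal if $k-d$ is odd and $d\ge2\sqrt{k}$.

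For $s\ge2$ and $k\ge3$ none of the thresholds is known, and research has concentrated on $d=k-1$. Bedenknecht and Reiher~\cite{BR} proved $\alpha^{(3)}_2(2)\le4/5$, which Bandyopadhyay, Lo, and Mycroft~\cite{BLM} improved to~$7/9$. The following general bound appears in~\cite{PSS}.

\begin{theorem}[Pavez-Sign\'e, Sanhueza-Matamala, and Stein]
For $k\ge2$, $s\ge1$, and $t=k+s-1$ we have $\alpha^{(k)}_{k-1}(s)\le1-\big(\binom{t-1}{k-1}+\binom{t-2}{k-2}\big)^{-1}$. \qed
\end{theorem}

Lang and Sanhueza-Matamala~\cite[\S2]{LS} survey these thresholds and remark that they have no conjecture for their general behaviour. Our main result solves the problem for squares asymptotically in~$k$. It applies to minimum vertex degree, to minimum pair degree, and indeed to all but the $\log^3k$ largest values of~$d$.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $k_0$ such that all $k\ge k_0$ and $1\le d\le k-\log^3k$ satisfy
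\[
\alpha^{(k)}_d(2)=1-(1\pm\eta)\sqrt{\frac{128}{27\pi}}\cdot\frac1{k\sqrt{k-d}}\,.
\]
\end{theorem}

In particular, the threshold for squares is not a function of $k-d$. For higher powers we obtain the order of magnitude.

\begin{theorem}\label{thm:powers}
For every $s\ge2$ there are $c_s,C_s>0$ such that all sufficiently large $k$ and all $1\le d\le k-\log^3k$ satisfy
\[
\frac{c_s}{k^{s-1}\sqrt{k-d}}\le1-\alpha^{(k)}_d(s)\le\frac{C_s}{k^{s-1}\sqrt{k-d}}\,.
\]
\end{theorem}

The $s$-th power of a tight cycle in $H$ is a tight cycle in the hypergraph of $(k+s-1)$-cliques of~$H$. For $d\ge2\sqrt k$ one can thus deduce the first inequality of Theorem~\ref{thm:powers} from~\cite{LWZZ}. For squares this reduction gives the constant $\sqrt{2/\pi}\approx0.80$, whereas the true constant is about~$1.23$. So we have to find tight Hamiltonian cycles in clique hypergraphs whose degrees may lie below the threshold for tight Hamiltonicity.

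The example behind Theorem~\ref{thm:main} modifies that of Han and Zhao. Let $t=k+s-1$ and $j=\lfloor t/4\rfloor$, and split $V$ into sets $A$ and $B$ with $|A|=jn/t$. In any cyclic ordering of~$V$, an interval of $t$ vertices contains on average $j$ vertices of~$A$, and this number changes by at most one when the interval is shifted. Hence
\begin{equation}\label{eq:interval}
\text{some interval of $t$ vertices contains exactly $j$ vertices of $A$.}
\end{equation}
It therefore suffices to delete one edge from every $t$-set of this kind.

Doing so economically is Tur\'an's problem. A \emph{Tur\'an $(t,k)$-system} is a family of $k$-sets such that every $t$-set of vertices contains one of them. As $n\to\infty$, the least density of such a system increases to a limit $\tau(t,k)\ge1/\binom tk$. Pikhurko~\cite{Pik} proved
\begin{equation}\label{eq:Pik}
\tau(k+1,k)\le\frac7k\qquad\text{and}\qquad\tau(k+R,k)=O_R(k^{-R})\,,
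\end{equation}
and the first bound was improved to $4/(k+2)$ in~\cite{GKPW}. Our example needs the optimal constant. Whether it equals~$1$ is asked in~\cite{Pik}, so we include a proof of the following auxiliary result.

\begin{prop}\label{prop:turan}
We have $\tau(k+1,k)=(1+o(1))/k$.
\end{prop}

Our methods do not cover the case $k-d<\log^3k$, which includes the codegree problem, and they do not determine the constant for $s\ge3$. The above example with $|A|\approx n/(2s)$ suggests a value for that constant.

\begin{question}
Does $\binom{k+s-1}{k}\sqrt k\,\big(1-\alpha^{(k)}_1(s)\big)$ tend to $\sqrt{s/\pi}\,\big(1-\frac1{2s}\big)^{1/2-s}$ for every fixed $s\ge3$?
\end{question}

\subsection{Overview and organisation}
By a theorem of Lang and Sanhueza-Matamala, it is enough to find in the clique hypergraph a tight component that has density above~$1/2$, a perfect fractional matching, and a closed walk of suitable order. We recall this in Section~\ref{sec:prelim}. In Section~\ref{sec:lower} we prove Proposition~\ref{prop:turan} and complete the example.

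The main step is the \emph{component lemma} in Section~\ref{sec:comp}. We expose a random tuple of vertices one entry at a time and follow the conditional densities of the components. If no component dominates at the start, then these densities must fluctuate. A martingale version of Bobkov's proof~\cite{Bob} of the Gaussian isoperimetric inequality shows by how much. On the other hand, all fluctuations are caused by missing edges of~$H$. For squares, the contribution of one missing edge is the standard deviation of the degrees in an auxiliary graph. The variance of these normalised degrees is at most $27/256$, with equality for a clique on three quarters of the vertices. This accounts for both the constant in Theorem~\ref{thm:main} and the size of~$A$.

The \emph{matching lemma} and the \emph{closed walk lemma} follow in Sections~\ref{sec:match} and~\ref{sec:walk}. In Section~\ref{sec:proof} we put the parts together.

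\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $s\ge2$ is fixed, $t=k+s-1$, and $r=k-d$. Asymptotic notation refers to $k\to\infty$ and is uniform in~$d$. The number $n$ of vertices is always sufficiently large in terms of~$k$. We write $x_+=\max(x,0)$, and $V^{(k)}$ for the family of $k$-subsets of~$V$. Random vertices are uniform and independent unless stated otherwise.

The \emph{clique hypergraph} $\cK(H)$ consists of the $t$-sets spanning cliques in~$H$. Two of its edges are adjacent if they share $t-1$ vertices. The components of this adjacency relation are the \emph{tight components}. A \emph{closed walk of order $m$} is a cyclic sequence of $m$ vertices, any $t$ consecutive ones of which form an edge. A \emph{perfect fractional matching} is a nonnegative weighting of the edges in which each vertex of~$H$ receives total weight~$1$.

We call a $k$-tuple a \emph{non-edge} unless its entries are distinct and form an edge of~$H$. For a tuple~$S$ of length at most $k$, let $\phi(S)$ be the probability that a random extension of $S$ to a $k$-tuple is a non-edge. Sections~\ref{sec:comp}--\ref{sec:walk} share the following assumptions.

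\begin{setup}\label{setup}
Let $s\ge2$ and $\eta\in(0,1)$ be fixed, let $k$ be sufficiently large, and let $1\le d\le k-\log^3k$. Put $\gamma=\sqrt{27}/16$ if $s=2$ and $\gamma=1/2$ otherwise, and set
\[
\lambda=\frac{1-\eta}{\gamma\sqrt{2\pi r}}\qquad\text{and}\qquad\eps=\lambda\Big/\binom tk\,.
\]
Let $H=(V,E)$ be a sufficiently large $k$-uniform hypergraph in which $\phi(S)\le\eps$ for every tuple~$S$ of at most $d$ distinct vertices.
\end{setup}

\subsection{Hamilton frameworks}
We use the following special case of~\cite[Theorem~1.1]{LS}.

\begin{theorem}[Lang and Sanhueza-Matamala]\label{thm:LS}
Let $1\le d<k$, $\alpha\in[0,1]$, and $\delta>0$. Suppose that for every sufficiently large $k$-uniform $H$ with $\delta_d(H)\ge\alpha\binom{n-d}{k-d}$ some tight component of~$\cK(H)$ has
\begin{enumerate}[label=\rmlabel]
\item\label{it:half} at least $(1/2+\delta)\binom nt$ edges,
\item a perfect fractional matching,
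\item and a closed walk whose order is $1$ modulo $t$.
\end{enumerate}
Then $\alpha^{(k)}_d(s)\le\alpha$. \qed
\end{theorem}

In place of~\ref{it:half}, the theorem in~\cite{LS} asks only for consistency: if two clique hypergraphs arise from one hypergraph on $n+1$ vertices by deleting a vertex, then the union of their chosen components has to be tightly connected. Under~\ref{it:half} the two components share an edge, so this holds.

\subsection{Variance of degrees}
Let $G$ be a symmetric $[0,1]$-valued function on $B^2$, where $B$ is a finite set. If the mean of $G$ is $x^2\ge1/2$, then its normalised degree function has second moment at most $x^3$. This is the asymptotic form of a theorem of Ahlswede and Katona~\cite{AK} (see also~\cite{RW}). We need a weighted consequence.

\begin{lemma}\label{lem:var}
Let $V$ be finite, let $G\colon V^2\to[0,1]$ be symmetric, and let $a\colon V\to[0,1]$. Then the function $D(v)=\EE_z\,a(z)G(z,v)$ has variance at most $27/256$.
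\end{lemma}

\begin{proof}
The variance is convex in $a$, so we may assume that $a$ is the indicator function of a set~$B$ of density~$\beta$. If $\beta\le1/2$, then $\Var D\le1/16$. So let $\beta>1/2$ and put $u=D/\beta$. Replacing $G$ by $1-G$ if necessary, we may assume that the mean of $u$ on $B$ is $x^2\ge1/2$. Since $0\le u\le1$, the Ahlswede--Katona theorem gives $\EE(u-u^2)\ge\beta(x^2-x^3)$. With $y=\EE u\ge\beta x^2$ we obtain
\[
\Var u\le y-y^2-\beta x^2(1-x)\,.
\]
If $\beta x^2\ge1/2$, then $y-y^2\le\beta x^2-\beta^2x^4$, whence $\Var D\le(\beta x)^3-(\beta x)^4\le27/256$. Otherwise $x_0=(2\beta)^{-1/2}$ lies in $(x,1)$. As $x^2(1-x)$ decreases on $[2/3,1]$, we get
\[
\Var D\le\beta^2\big(\tfrac14-\beta x_0^2(1-x_0)\big)=(\beta x_0)^3-(\beta x_0)^4\le\tfrac{27}{256}\,.\qedhere
\]
\end{proof}

\section{Lower bound construction}\label{sec:lower}

\subsection{Tur\'an systems}
A family $T$ \emph{covers} a set $X$ if some member of $T$ is a subset of~$X$. We first cover almost all $(k+1)$-sets.

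\begin{lemma}\label{lem:almost}
For every $\delta>0$ there is $Q$ such that the following holds for all large $k$ and all large multiples $n$ of~$Q$. There is a random family $T\subseteq V^{(k)}$ on $n$ vertices whose expected density is at most $(1+\delta)/k$ and for which the expected proportion of uncovered $(k+1)$-sets is at most~$\delta$.
\end{lemma}

The idea is to give a typical $(k+1)$-set $X$ a list of vertex classes. These classes take turns in trying to cover $X$ by a set $X-v$ with $v$ in the class, and they stop after the first success. The set $X-v$ does not reveal the class of~$v$. We therefore accept it only if it passes the test for every possible class. The tests for the wrong classes will behave like independent coin tosses.

\begin{proof}
Choose $c>0$ small in terms of $\delta$, then a large integer $L$, then a large prime $q$, and put $Q=qL$. Split $V$ into \emph{classes} $V_1,\dots,V_Q$ of equal size. The \emph{type} of a set $X$ is the vector $(|X\cap V_a|)_{a\in[Q]}$.

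\smallskip
\noindent\emph{Step 1: Bases.} This step uses linear algebra over a finite field, a tool applied to a related Tur\'an problem in~\cite{EIL}. Fix $w\in\mathbb F_q^{k+1}\setminus\{0\}$ and choose independent uniform vectors $w_{a,j}\in\mathbb F_q^{k+1}$ for $a\in[Q]$ and $j\in[k+1]$. The vectors \emph{of a type} $b$ are the $w_{a,j}$ with $j\le b_a$, and its \emph{top vectors} are the $w_{a,b_a}$. We call $b$ a \emph{base} if
\begin{enumerate}[label=\rmlabel]
\item $|b_a-k/Q|\le k^{2/3}$ for all $a$,
\item its \emph{defect} $\ell=k+1-\sum_ab_a$ lies in $[L/2,2L]$,
\item\label{it:comb} and $w$ is a linear combination of the vectors of $b$ in which all $Q$ top vectors have nonzero coefficients.
\end{enumerate}
A \emph{representation} of a $(k+1)$-set $X$ is a pair $(b,G)$ such that $b$ is a base, $G\subseteq[Q]$, and $X$ has type $b+\mathbf 1_G$. By the union bound over the coefficients, \ref{it:comb} has probability at most $q^{-\ell}(1-1/q)^Q$. So the expected number of representations of any $X$ is at most
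\begin{equation}\label{eq:reps}
\sum_{G\subseteq[Q]}q^{-|G|}(1-1/q)^Q=(1-q^{-2})^Q\le1\,.
\end{equation}

All but a proportion $o(1)$ of the $(k+1)$-sets $X$ meet every class in $k/Q\pm(k^{2/3}-1)$ vertices. Fix such a set. With probability at least $1-2/q$ the vectors of its type form a basis, and then the coordinate vector of $w$ is uniform among the nonzero vectors. Let $G$ be the set of classes whose top vector has coefficient zero. Up to errors $o(1)$, we have $|G|\notin[L/2,2L]$ with probability at most $4/L$, and the last two coefficients of some class both vanish with probability at most $Q/q^2=L/q$. If neither happens, then $G$ yields a representation. Thus
\begin{equation}\label{eq:hasrep}
\PP(\text{$X$ has no representation})\le\delta/3\,.
\end{equation}

\smallskip
\noindent\emph{Step 2: The family $T$.} Fix the vectors $w_{a,j}$. We carry out the following construction independently for every base $b$. Let $\ell$ be its defect. A \emph{configuration} is a pair $(X,g)$, where $g=(g_1,\dots,g_\ell)$ is a sequence of distinct elements of $[Q]$ and $X$ has type $b+\mathbf 1_{\{g_1,\dots,g_\ell\}}$. Its \emph{core} is the set $X\setminus(V_{g_1}\cup\dots\cup V_{g_\ell})$. For each possible core we choose a uniformly random ordering of the $\ell$ classes it misses. A configuration $(X,g)$ is \emph{aligned} if $g$ is the ordering chosen for its core.

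Let $i\in[\ell]$ and $v\in X\cap V_{g_i}$. The \emph{key} of $v$ in $(X,g)$ is the triple
\[
\Big(i,\ (g_j)_{j\ne i},\ (X-v)\setminus\bigcup\nolimits_{j>i}V_{g_j}\Big)\,,
\]
and $i$ is the \emph{level} of this key. We \emph{mark} every possible key of level $i$ with probability $c_iQ/k$, where
\[
c_i=c\,\big(\ell!\,\mathrm e^{c(i-1)}\big)^{Q-\ell}.
\]
All marks and orderings are independent. For $a\notin\{g_1,\dots,g_\ell\}$, an \emph{$a$-neighbour at $v$} is a configuration $(X-v+z,g')$, where $z\in V_a\setminus X$ and $g'$ arises from $g$ on replacing $g_i$ by~$a$.

Two further notions are defined by recursion on $i$. Every configuration is \emph{$0$-silent}. A vertex $v\in X\cap V_{g_i}$ is \emph{active} if its key is marked and all neighbours at $v$ are aligned and $(i-1)$-silent. The configuration is \emph{$i$-silent} if it is $(i-1)$-silent and $X\cap V_{g_i}$ has no active vertex. By induction, $i$-silence does not depend on which vertices $X$ has in the classes $V_{g_j}$ with $j>i$. In particular, the choice of $z$ in an $a$-neighbour is immaterial, and we regard $v$ as having $Q-\ell$ neighbours.

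We call $(X,g,v)$ with $v\in X\cap V_{g_i}$ a \emph{witness} if $(X,g)$ is aligned and $(i-1)$-silent and $v$ is active. Let $T$ consist of the sets $X-v$ for all witnesses of all bases.

\begin{claim}\label{clm:indep}
Fix $M$ and $0\le i\le\ell$. Prescribe the orderings of at most $M$ cores, and consider at most $M$ configurations with distinct cores. Then the indicators of their being $i$-silent are, up to $o(1)$ in total variation, independent with mean $\mathrm e^{-ci}$. The error is uniform in all these data.
\end{claim}

\begin{proof}
We use induction on $i$, for all $M$ at once. The case $i=0$ is trivial.

Two of the given configurations, say $(X,g)$ and $(X',g')$, share at most one key of level~$i$. Indeed, a common key with $g_i=g_i'$ would make their cores equal. If $g_i\ne g'_i$, then a common key implies $X'\cap V_{g_i}=(X-v)\cap V_{g_i}$, which determines~$v$. Now expose the marks of level~$i$. With probability $1-o(1)$ no shared key is marked. So the numbers of vertices with marked keys are asymptotically independent Poisson variables with mean~$c_i$.

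For a fixed configuration, the core of the $a$-neighbour at $v$ determines $a$ and~$v$. Thus only $O(1)$ vertices have a neighbour whose core is prescribed or belongs to a given configuration. Likewise, only $O(k)$ pairs of vertices have neighbours with a common core. Apart from the shared keys, both keys of such a pair are marked with probability $O(k^{-2})$. So with probability $1-o(1)$ the neighbours at the marked vertices have distinct cores, which also differ from all cores mentioned in the claim.

Next expose the orderings of these new cores. Each neighbour is aligned independently with probability $1/\ell!$. The number of neighbours is bounded in probability, and $(i-1)$-silence does not involve marks of level~$i$. We may therefore apply the induction hypothesis to the given configurations together with these neighbours. It shows that, asymptotically, each marked vertex is active with probability $(\mathrm e^{-c(i-1)}/\ell!)^{Q-\ell}=c/c_i$, independently of the others and of the $(i-1)$-silence of the given configurations. Hence the numbers of active vertices are asymptotically independent Poisson variables with mean~$c$, and the claim follows.
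\end{proof}

\noindent\emph{Step 3: Counting.} Suppose that $X$ has a representation $(b,G)$, and condition on the ordering~$g$ chosen for the corresponding core. If $(X,g)$ is not $\ell$-silent, then the first level with an active vertex provides a witness, and $X$ is covered. By Claim~\ref{clm:indep} this fails with probability at most $\mathrm e^{-cL/2}+o(1)$. Together with~\eqref{eq:hasrep} this proves the assertion on uncovered sets.

Applying Claim~\ref{clm:indep} to $(X,g)$ and its neighbours at a vertex $v\in X\cap V_{g_i}$, we see that $(X,g,v)$ is a witness with probability $(c\,\mathrm e^{-c(i-1)}+o(1))Q/k$. We sum over $v$ and $i$ and use~\eqref{eq:reps}. This bounds the expected total number of witnesses by
\[
\Big(\frac c{1-\mathrm e^{-c}}+o(1)\Big)\binom n{k+1}\,.
\]
Finally, let $(X,g,v)$ be a witness with $v\in V_{g_i}$, and put $e=X-v$. The definition of a witness treats the $Q-\ell+1$ classes outside $\{g_j\colon j\ne i\}$ symmetrically. So every vertex $z\notin e$ in one of these classes gives a witness $(e+z,g',z)$. Hence there are at least $\big((1-2/q)n-k\big)|T|$ witnesses, and $\EE|T|\le\frac{1+\delta}k\binom nk$ follows.
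\end{proof}

The remaining sets are covered as in the recursion of Pikhurko~\cite{Pik}.

\begin{proof}[Proof of Proposition~\ref{prop:turan}]
Only the upper bound needs proof. Let $\delta>0$ be small, and put $m=\lfloor\sqrt\delta k\rfloor$ and $k'=k-m-1$. On a large ordered set $V$ take $T\subseteq V^{(k')}$ from Lemma~\ref{lem:almost} and a Tur\'an $(m+1,m)$-system $T'$ of density at most $7/m$. Relabel both by independent random permutations.

Select a $k$-set if its first $k'$ elements form a member of~$T$. Select it also if its first $k'+1$ elements are not covered by $T$ and its last $m$ elements form a member of~$T'$. Every $(k+1)$-set contains a selected set: of the first kind if its first $k'+1$ elements are covered by $T$, and of the second kind otherwise. The expected density of the selected sets is at most $(1+\delta)/k'+7\delta/m\le(1+10\sqrt\delta)/k$.
\end{proof}

\subsection{The example}

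\begin{prop}\label{prop:example}
If $1\le d\le k-\log^3k$ and $m=k-\lfloor t/4\rfloor$, then
\[
1-\alpha^{(k)}_d(s)\le(1+o(1))\sqrt{\frac8{3\pi r}}\;\tau(m+s-1,m)\,.
\]
\end{prop}

\begin{proof}
Put $j=\lfloor t/4\rfloor$ and $\tau=\tau(m+s-1,m)$. Let $n$ be a large multiple of $t$, and split $V$ into $A$ and $B$ with $|A|=jn/t$. For every $U\in A^{(j)}$ let $T_U$ be an independent random copy on $B$ of a Tur\'an $(m+s-1,m)$-system of density at most~$\tau$. Let $H$ consist of all $k$-sets except the sets $U\cup W$ with $W\in T_U$. No $t$-set with exactly $j$ vertices in $A$ is a clique. By~\eqref{eq:interval}, $H$ does not contain the $s$-th power of a tight Hamiltonian cycle.

Consider a $d$-set $S$ and let $i=j-|S\cap A|$. As $n\to\infty$, the proportion of $k$-sets containing~$S$ that have exactly $j$ vertices in $A$ tends to
\[
p=\PP\big(\mathrm{Bin}(r,j/t)=i\big)\le(1+o(1))\big(2\pi r\cdot\tfrac3{16}\big)^{-1/2}.
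\]
If $i\le0$, then $p\le(4/5)^r=o(\tau/\sqrt r)$, because $\tau\ge t^{-s}$ and $r\ge\log^3k$. If $1\le i\le r$, then the number of missing edges containing $S$ is a sum of at most $n^i$ independent variables, one for each $U\supseteq S\cap A$, each bounded by $n^{r-i}$. By Hoeffding's inequality the proportion of missing edges at $S$ is at most $(1+o(1))p\tau$, except with a probability that is exponentially small in~$n$. A union bound over $S$ completes the proof.
\end{proof}

\section{Component lemma}\label{sec:comp}

For a tight component $C$ of $\cK(H)$ we write $\vec C\subseteq V^t$ for the set of all orderings of its edges. This section is devoted to the following result.

\begin{prop}[Component lemma]\label{prop:comp}
Given Setup~\ref{setup}, there are $\delta=\delta(\eta)>0$ and a tight component $C$ of $\cK(H)$ such that every vertex is the first entry of at least $(1/2+\delta)n^{t-1}$ tuples in~$\vec C$.
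\end{prop}

A random tuple has repeated entries with probability $O(k^2/n)$. All random variables in this section are bounded in terms of~$k$, and $n$ is arbitrarily large. We therefore suppress the contribution of such tuples to expectations.

\subsection{Colours and martingales}
We colour the tuples $Y\in V^{t+1}$. If deleting some entry of~$Y$ leaves a clique, then $\chi(Y)$ is the tight component of this clique. Any two such cliques share at least $t-1$ vertices, so this is well defined. All other tuples receive one extra colour. The colouring~$\chi$ is invariant under permuting the entries, and
\begin{equation}\label{eq:const}
\text{if $X\in V^t$ is a clique, then $\chi(X,v)$ does not depend on $v$.}
\end{equation}

Let $X=(x_1,\dots,x_t)$ be random and $S_j=(x_1,\dots,x_j)$. Let $N=N(X)$ be the number of non-edges among the $\binom tk$ subtuples of length $k$, so that $X$ is a clique if and only if $N=0$. For a tuple $S$ and a colour $c$, let $M_c(S)$ be the probability that a random extension of $S$ to a $(t+1)$-tuple has colour~$c$. If $S$ has length $j\le t$, we put
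\[
\kappa(S)=\EE[N\mid S_j=S]\qquad\text{and}\qquad g_c(S)\colon v\longmapsto M_c(S,v)-M_c(S)\,.
\]
We view $g_c(S)$ as an element of $L^2(V)$, with the uniform probability measure on~$V$. By symmetry $g_c(S_j)=\EE[g_c(X)\mid S_j]$, and by~\eqref{eq:const} we have $g_c(X)=0$ whenever $N=0$. Since $g_c(X)$ is a centred indicator function, it follows that
\begin{equation}\label{eq:lip}
\|g_c(S)\|\le\tfrac12\kappa(S)\qquad\text{and}\qquad|M_c(S,v)-M_c(S,v')|\le\kappa(S)\quad\text{for all $v,v'$.}
\end{equation}
Moreover, $\kappa(S)\le\lambda$ for every tuple of at most $d$ distinct vertices. We abbreviate
\[
M_j=\max_cM_c(S_j)\,,\qquad\sigma_j=\max_c\|g_c(S_j)\|\,,\qquad\kappa_j=\kappa(S_j)\,.
\]

Let $I$ be the Gaussian isoperimetric function, that is, the standard normal density evaluated at the standard normal quantile. It satisfies $I(x)=I(1-x)$, $I(0)=0$, $I(1/2)=1/\sqrt{2\pi}$, and $II''=-1$. Choose $\delta\in(0,1/10)$ so small that
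\begin{equation}\label{eq:delta}
\sqrt{2\pi}\,I(3\delta)+\delta<\eta\,.
\end{equation}
It suffices to prove $M_0>1/2+\delta$. Indeed, the extra colour has density at most $\lambda=o(1)$, so the most frequent colour is then a tight component~$C$. By~\eqref{eq:const} and~\eqref{eq:lip}, each vertex $v$ starts a proportion of at least $M_C(v)-\kappa(v)\ge1/2+\delta-2\lambda$ of tuples in $\vec C$. This gives the proposition with $\delta/2$ in place of~$\delta$. From now on we assume for contradiction that
\begin{equation}\label{eq:assume}
M_0\le1/2+\delta\,.
\end{equation}

\subsection{A change of measure}
The degree condition controls $\kappa_j$ pointwise only for $j\le d$. So we want to start the process at time $d$, from a tuple without a dominant colour.

\begin{lemma}\label{lem:balanced}
We have $\PP(M_d\le1/2+2\delta)\ge k^{-2}$.
\end{lemma}

\begin{proof}
Suppose not. Take two independent random $d$-tuples and turn one into the other by replacing the entries one by one. With probability at least $1-2/k$, each of the $d+1$ tuples~$S$ that occur has distinct entries and a colour $c$ with $M_c(S)>1/2+2\delta$. By~\eqref{eq:lip} this colour is the same for all of them. Fixing the first tuple suitably, we find one colour $c$ with $\PP(M_c(S_d)>1/2+2\delta)\ge1-2/k$. This contradicts~\eqref{eq:assume}.
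\end{proof}

We define
\[
\omega=\omega(S_d)=\exp\Big(-\frac{3\log k}\delta\big(M_d-\tfrac12-2\delta\big)_+\Big)
\qquad\text{and}\qquad\tE Z=\frac{\EE\,\omega Z}{\EE\,\omega}\,.
\]
Lemma~\ref{lem:balanced} gives $\EE\omega\ge k^{-2}$, so that
\begin{equation}\label{eq:start}
M_d\le1/2+3\delta\quad\text{with probability at least $1-1/k$ in the new measure.}
\end{equation}
By~\eqref{eq:lip} and $\lambda\log k=o(1)$,
\begin{equation}\label{eq:swap}
\text{changing one entry of $S_d$ multiplies $\omega$ by $1+o(1)$.}
\end{equation}
In the new measure the entries $x_{d+1},\dots,x_t$ remain uniform and independent of $S_d$. Thus $(\kappa_j)_{j\ge d}$ is still a martingale, and $\tE\kappa_j\le\lambda$.

\subsection{The effect of a missing edge}
Put $\rho_j=(\sigma_j-\gamma\kappa_j)_+$. The next lemma states that on average the factor $1/2$ in~\eqref{eq:lip} can be replaced by~$\gamma$.

\begin{lemma}\label{lem:flux}
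We have $\sum_{j=d}^{t-1}\tE\rho_j=o(r\lambda)$.
\end{lemma}

\begin{proof}
For $s\ge3$ all $\rho_j$ vanish, so let $s=2$ and $t=k+1$. We work in the Hilbert space $\bigoplus_cL^2(V)$, where the vector $g(X)=(g_c(X))_c$ has norm at most~$1$. With the convention $0/0=0$, set
\[
\Xi=g(X)/N\qquad\text{and}\qquad\xi_j=g(S_j)/\kappa_j\,.
\]
These vectors lie in the unit ball, and $\kappa_j\xi_j=\EE[N\Xi\mid S_j]$. Consider the closed convex set
\[
\cB=\{h\colon\|h_c\|\le\gamma\text{ for all }c\}\,.
\]

Let $Y_i$ indicate that deleting $x_i$ from $X$ leaves a non-edge, so that $N=\sum_iY_i$. The key observation is that
\begin{equation}\label{eq:key}
\text{if $Y_i=1$, then the average of $\Xi$ over $x_i$ lies in $\cB$.}
\end{equation}
To see this, let $e$ be the non-edge in question. The $c$-component of the average is the centred version of
\[
v\longmapsto\EE_z\,N(e,z)^{-1}\,\mathbf 1[\chi(e,z,v)=c]\,.
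\]
The indicator is symmetric in $z$ and $v$, so Lemma~\ref{lem:var} yields~\eqref{eq:key}.

To make use of~\eqref{eq:key} for entries that are already exposed, we show that $\xi_j$ hardly depends on any single one of them. Let $\Pi$ be the nearest point projection onto $\cB$ and put
\[
\Lambda(\xi,h)=\langle\xi-\Pi\xi,\,h-\Pi\xi\rangle\,.
\]
This function is affine in $h$, it is nonpositive for $h\in\cB$, and $\Lambda(\xi,\xi)=\dist(\xi,\cB)^2$. Both $\Pi$ and $\mathrm{id}-\Pi$ are contractions fixing~$0$. Hence on the unit ball $\Lambda$ is bounded by $2$ and $3$-Lipschitz in~$\xi$. For $d<j\le k$ we have
\[
D_j:=\tE\big[\kappa_j\dist(\xi_j,\cB)^2\big]=\tE\big[N\Lambda(\xi_j,\Xi)\big]=\sum_{i=1}^t\tE\big[Y_i\Lambda(\xi_j,\Xi)\big]\,.
\]

If $i>j$, then $\omega$, $Y_i$, and $\xi_j$ do not depend on $x_i$, and the $i$-th term is nonpositive by~\eqref{eq:key}. For the same reason $\tE[Y_j\Lambda(\xi_{j-1},\Xi)]\le0$. If $i\le j$, we exchange $x_i$ and~$x_j$, which preserves $\xi_j$ and~$\Xi$. By~\eqref{eq:swap} and $\tE Y_j\le\eps$, the $i$-th term equals the $j$-th term up to $o(\eps)$. Writing $\phi_j=\phi(S_j)$, we have $\EE[Y_j\mid S_j]=\phi_{j-1}$, and therefore
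\begin{equation}\label{eq:D}
D_j\le3t\,\tE\big[\phi_{j-1}\|\xi_j-\xi_{j-1}\|\big]+o(\lambda)\,.
\end{equation}

Now put
\[
a_j=\tE|\phi_j-\phi_{j-1}|\qquad\text{and}\qquad b_j=\tE\big[\kappa_j\|\xi_j-\xi_{j-1}\|\big]\,.
\]
Note that $\kappa_j=\sum_{i\le j}\phi(S_j-x_i)+(t-j)\phi_j$. The same exchange shows $\tE|\phi(S_j-x_i)-\phi_j|\le2a_j$ for all $i\le j$, whence $\tE|\kappa_j-t\phi_{j-1}|\le3ta_j$. So~\eqref{eq:D} implies
\begin{equation}\label{eq:D2}
D_j\le3b_j+18ta_j+o(\lambda)\,.
\end{equation}

Both $a_j$ and $b_j$ measure martingale increments. If we reweight the new measure by~$N$, then $(\xi_j)_{j\ge d}$ becomes a martingale in the unit ball. Its increments are orthogonal, so $\sum_j\tE[\kappa_j\|\xi_j-\xi_{j-1}\|^2]\le\tE N\le\lambda$. By the Cauchy--Schwarz inequality, $\sum_jb_j\le\lambda\sqrt r$. Next, $(\phi_j)_{d\le j\le k}$ is a $[0,1]$-valued martingale with some mean $p\le\eps$. Pinsker's inequality for the densities $\phi_j/p$ and $\phi_{j-1}/p$ gives
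\[
a_j^2\le2p\,\big(\tE\,\phi_j\log\phi_j-\tE\,\phi_{j-1}\log\phi_{j-1}\big)\,.
\]
Summing and using Jensen's inequality we find $\sum_ja_j^2\le2p^2\log(1/p)=O(\eps^2\log k)$, so that $\sum_jta_j=O(\lambda\sqrt{r\log k})$.

As $r\ge\log^3k$, we conclude from~\eqref{eq:D2} that $\sum_jD_j=o(r\lambda)$. Finally, $\rho_j\le\kappa_j\dist(\xi_j,\cB)$, and thus
\[
\sum_{j=d}^k\tE\rho_j\le\lambda+\Big(r\lambda\sum_{j=d+1}^kD_j\Big)^{1/2}=o(r\lambda)\,.\qedhere
\]
\end{proof}

\subsection{Proof of the component lemma}
We now use Bobkov's functional~\cite{Bob} along a martingale, in the manner of Barthe and Maurey~\cite{BM}.

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
For $x\in[0,1]$ let
\[
J(x)=(1-\delta)\,I\big(\max(\tfrac12,\,x-3\delta)\big)\,.
\]
This function is positive and continuously differentiable. It is constant on $[0,1/2+3\delta]$ and satisfies $JJ''=-(1-\delta)^2$ on the rest of the interval. Hence there is $\delta_1\in(0,\delta)$ such that
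\[
J(x+h)\ge J(x)+J'(x)h-\frac{h^2}{2J(x)}\qquad\text{whenever $|h|\le\delta_1$.}
\]
We claim that, if $d\le j<t$ and $\kappa_j\le\delta_1$, then
\begin{equation}\label{eq:step}
\big(\EE[J(M_{j+1})\mid S_j]\big)^2\ge J(M_j)^2-\sigma_j^2\,.
\end{equation}
By~\eqref{eq:lip} no density changes by more than $\delta_1$ in this step. If $M_j\le1/2+2\delta$, this gives $J(M_{j+1})=J(M_j)$. Otherwise the most frequent colour $c$ stays the same, and $M_{j+1}-M_j=g_c(S_j)(x_{j+1})$. Then the expectation is at least $J(M_j)-\sigma_j^2/(2J(M_j))$, which implies~\eqref{eq:step}.

For $d\le j\le t$ put
\[
\Phi_j=\sqrt{J(M_j)^2+(j-d+1)\gamma^2\kappa_j^2}\,.
\]
Let $\kappa_j\le\delta_1$. The Euclidean norm is convex, $(\kappa_j)$ is a martingale, and $\sigma_j+\gamma\kappa_j\le\kappa_j$. So~\eqref{eq:step} yields
\[
\big(\EE[\Phi_{j+1}\mid S_j]\big)^2\ge\Phi_j^2+\gamma^2\kappa_j^2-\sigma_j^2\ge\Phi_j^2-\kappa_j\rho_j\,,
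\]
and consequently
\begin{equation}\label{eq:sub}
\EE[\Phi_{j+1}\mid S_j]\ge\Phi_j-\frac{\kappa_j\rho_j}{\Phi_j}\ge\Phi_j-\frac{\rho_j}{\gamma\sqrt{j-d+1}}\,.
\end{equation}
The expected losses in~\eqref{eq:sub} add up to $o(1)$. Indeed, fix $\theta>0$ and recall $\lambda\sqrt r=O(1)$. The first $\theta r$ indices contribute $O(\sqrt\theta)$, because $\tE\rho_j\le\lambda$. By Lemma~\ref{lem:flux} the others contribute $o(r\lambda)/\sqrt{\theta r}=o(1)$.

Let $\nu$ be the first $j\ge d$ with $\kappa_j>\delta_1$ or $j=t$. Optional stopping and~\eqref{eq:start} give
\[
\tE\Phi_\nu\ge\tE\Phi_d-o(1)\ge\frac{1-\delta}{\sqrt{2\pi}}-o(1)\,.
\]
On the other hand $\tE\kappa_\nu\le\lambda$, so that $\kappa_\nu\le\delta_1$ with probability $1-o(1)$. In this event $\nu=t$ and $N=0$, whence $M_\nu=1$ by~\eqref{eq:const}. Therefore
\[
\tE\Phi_\nu\le\tE J(M_\nu)+\gamma\sqrt{r+s}\;\tE\kappa_\nu\le I(3\delta)+\frac{1-\eta}{\sqrt{2\pi}}+o(1)\,.
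\]
The last two estimates contradict~\eqref{eq:delta}. So~\eqref{eq:assume} is false.
\end{proof}

\section{Matching lemma}\label{sec:match}

Vertex degrees slightly above $1/2$ do not force a perfect fractional matching by themselves. We also use that the component has a small boundary.

\begin{prop}[Matching lemma]\label{prop:match}
Given Setup~\ref{setup}, the component $C$ from Proposition~\ref{prop:comp} has a perfect fractional matching.
\end{prop}

\begin{proof}
Otherwise Farkas' lemma provides $w\colon V\to\mathbb R$ with mean zero such that every edge of $C$ has positive total weight. Let $v$ be a vertex of minimum weight, say $w(v)=-a$. Put $m=t-1$ and $F=\{x\in V^m\colon(v,x)\in\vec C\}$. Then $F$ has density at least $1/2+\delta$, and
\begin{equation}\label{eq:heavy}
w(x_1)+\dots+w(x_m)>a\qquad\text{for all $x\in F$.}
\end{equation}
The set $Z$ of all $x$ for which $(v,x)$ is not a clique has density at most $\lambda=o(1)$. Changing one entry of a tuple in $F$ results in a tuple in $F\cup Z$.

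Choose $K$ large in terms of $\delta$, and then an integer $K'$ large in terms of~$K$. Let $V^+$ and $V^-$ consist of the $Kn/m$ heaviest and the $Kn/m$ lightest vertices, where we adjust $K$ slightly to make this number an integer. Let $W$ be the set of all other vertices. A tuple has \emph{profile} $(i,j)$ if it has $i$ entries in $V^+$ and $j$ entries in~$V^-$. Let $p(i,j)$ be the density of $F$ among the tuples with this profile.

Each profile with $i,j\le K'$ occurs with probability bounded away from zero, so $Z$ has density $o(1)$ within it. Random tuples with neighbouring profiles can be coupled so as to differ in one entry. Hence all $p(i,j)$ with $i,j\le K'$ agree up to $o(1)$. These profiles have total probability at least $1-\delta/4$, and so
\begin{equation}\label{eq:profile}
p(0,K')\ge1/2+\delta/2\,.
\end{equation}

Let $\mu^+$, $\mu$, $\mu^-$ be the means of $w$ on $V^+$, $W$, $V^-$. They satisfy $K\mu^++(m-2K)\mu+K\mu^-=0$. Let $w^-$ be the minimum and $w^-+\Delta$ the maximum of $w$ on~$W$. Since $(m-K)w^--Ka\le0$, we have $w^-\le a$.

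Consider a random tuple $x$ with profile $(0,K')$. For its $K'$ entries in $V^-$, the numbers $w^--w(x_i)$ are independent, lie in $[0,2a]$, and have mean $y=w^--\mu^-$. Their sum is at least $Ky-a$ with probability at least $1-\delta/8$. This is trivial if $Ky\le a$. Otherwise each of them has variance at most $2Ky^2$, and Chebyshev's inequality applies. Let $R$ be the sum of $w(x_i)-\mu$ over the entries in~$W$. In the likely event just described,
\begin{align*}
\sum_iw(x_i)&\le R+(m-K')\mu+(K'-K)w^-+K\mu^-+a\\
&=R+a-K(\mu^+-\mu)-(K'-K)(\mu-w^-)\le R+a-K\Delta\,.
\end{align*}
By~\eqref{eq:heavy} we get $p(0,K')\le\PP(R>K\Delta)+\delta/8$. The summands of $R$ are independent, centred, and bounded by~$\Delta$. If $\Var R\le(K\Delta/2)^2$, then $\PP(R>K\Delta)\le1/4$. Otherwise the Berry--Esseen theorem gives $\PP(R>0)\le1/2+2/K$. Both cases contradict~\eqref{eq:profile}.
\end{proof}

\section{Closed walk lemma}\label{sec:walk}

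As with the switchers of~\cite{LS22}, we obtain the closed walk by reordering the vertices of an edge.

\begin{prop}[Closed walk lemma]\label{prop:walk}
Given Setup~\ref{setup}, the component $C$ from Proposition~\ref{prop:comp} has a closed walk whose order is $1$ modulo~$t$.
\end{prop}

\begin{proof}
Call two tuples in $\vec C$ \emph{linked} if one can be turned into the other within $\vec C$ by changing one entry at a time. If two tuples in $\vec C$ differ in one entry, then any $t$ consecutive vertices of their concatenation form an edge of~$C$. So it suffices to link some $(x_1,\dots,x_t)$ to $(x_t,x_1,\dots,x_{t-1})$. Concatenating the tuples along the way and appending $x_t$, we return to the initial tuple after a number of steps that is $1$ modulo~$t$.

The permutations of the positions that take $X\in\vec C$ to a tuple linked to $X$ form a group. Linked tuples have the same group, and reordering $X$ conjugates it. Call two vertices of $X$ \emph{equivalent} if they are equal or their transposition belongs to this group. As $C$ is a tight component, the sizes of the equivalence classes are the same for all edges. If there is only one class, then the group is the full symmetric group and we are done. So suppose that the smallest class has size $j\le t/2$, and call a vertex of an edge \emph{special} if its class has size~$j$.

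For $S\in V^{t-1}$ let $D(S)$ be the proportion of vertices $z$ such that $(S,z)\in\vec C$ and $z$ is special in this edge. Since $\vec C$ has density at least $1/2$, we have $\EE D\ge j/(2t)$.

For $Y\in V^{t+1}$ let $P(Y)$ be the set of positions whose deletion leaves a tuple in~$\vec C$. If $a,b,c\in P(Y)$ are distinct, then $y_a$ and $y_b$ are equivalent in $Y-y_c$. To see this, replace $y_a$ by $y_c$, then $y_b$ by $y_a$, and finally $y_c$ by $y_b$. Consequently, if $z$ and $z'$ are both counted by $D(S)$, then $P(S,z,z')$ contains the last two positions and has size at most $j+1$. Let $\cY$ be the set of all $Y$ with $1\le|P(Y)|\le j+1$. By symmetry,
\[
\EE D^2\le\PP(\cY)\,\frac{(j+1)j}{(t+1)t}\,.
\]
Deleting a position outside $P(Y)$ from a tuple $Y\in\cY$ never leaves a clique, for such a clique would belong to~$C$. Hence $\PP(\cY)(t-j)/(t+1)\le\lambda$. Altogether
\[
\frac{j^2}{4t^2}\le\EE D^2\le\lambda\,\frac{j(j+1)}{t(t-j)}\le4\lambda\,\frac{j^2}{t^2}\,,
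\]
contrary to $\lambda=o(1)$.
\end{proof}

\section{The proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:powers}]
Fix $s\ge2$ and $\eta\in(0,1)$, let $k$ be large, and define $\gamma$ and $\eps$ as in Setup~\ref{setup}. Every sufficiently large $k$-uniform hypergraph $H$ with
\[
\delta_d(H)\ge\big(1-(1-\eta)\eps\big)\binom{n-d}{k-d}
\]
satisfies this setup. By Propositions~\ref{prop:comp}, \ref{prop:match}, and~\ref{prop:walk} the hypothesis of Theorem~\ref{thm:LS} holds. Since $\eta$ was arbitrary, we obtain
\[
1-\alpha^{(k)}_d(s)\ge\frac{1-o(1)}{\gamma\binom tk\sqrt{2\pi r}}\,.
\]
This is the first inequality of Theorem~\ref{thm:powers}. The second one follows from Proposition~\ref{prop:example} and~\eqref{eq:Pik}.

For $s=2$ we have $\binom tk=k+1$ and $\gamma^2=27/256$, so the bound above reads
\[
1-\alpha^{(k)}_d(2)\ge(1-o(1))\sqrt{\frac{128}{27\pi}}\cdot\frac1{k\sqrt r}\,.
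\]
Propositions~\ref{prop:example} and~\ref{prop:turan}, with $m=(3/4+o(1))k$, give the matching estimate
\[
1-\alpha^{(k)}_d(2)\le(1+o(1))\sqrt{\frac8{3\pi r}}\cdot\frac4{3k}=(1+o(1))\sqrt{\frac{128}{27\pi}}\cdot\frac1{k\sqrt r}\,.\qedhere
\]
\end{proof}

\end{document}
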